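\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pd}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
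\newcommand{\rf}{\mathrm{ref}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}

\begin{document}

\title[Refined curve counts and dispersionless KP]{Refined curve counts on rational surfaces and the dispersionless KP hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $q$-refined counts of rational curves on the blow-ups of the projective plane, which extend the Block--G\"ottsche polynomials and become the genus-zero Gromov--Witten invariants at $q=1$. We prove that their generating function, taken over all degrees, all multiplicities and all numbers of blown-up points, solves the dispersionless KP hierarchy. It is the only homogeneous solution that counts one line through two points and no curve of degree $d\ge 2$ with a point of multiplicity at least $d$. When $q$ is a primitive $r$-th root of unity, the solution reduces to the dispersionless $r$-th Gelfand--Dickey hierarchy of genus-zero $r$-spin theory, and the constants of the reduction are given by the unrefined counts.
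\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The theorems of Kontsevich \cite{Kon} and of Faber--Shadrin--Zvonkine \cite{FSZ}, both predicted by Witten \cite{Wit91,Wit93}, describe an entire intersection theory as one distinguished solution of an integrable hierarchy. For $r$-spin curves of genus zero, the hierarchy is the dispersionless $r$-th Gelfand--Dickey hierarchy
\begin{equation}\label{eq:GD}
\frac{\pd L}{\pd T_k}=\{(L^{k/r})_+,L\},\qquad L=z^r+\sum_{i=0}^{r-2}f_iz^i.
\end{equation}
Buryak, Clader and Tessler \cite{BCT} gave an enumerative meaning to the polynomial $L$ itself. It is a derivative of the potential of their closed extended $r$-spin theory, which also encodes the intersection numbers of $r$-spin disks \cite{BCT2}. All the systems \eqref{eq:GD} are reductions of the dispersionless Kadomtsev--Petviashvili (dKP) hierarchy. The subject of this paper is a curve-counting problem that is governed by the unreduced hierarchy and contains every one of these reductions.

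Let $X_n$ be the blow-up of $\PP^2$ at $n$ points. For a class $\beta=dH-\sum m_iE_i$, put $|\beta|:=3d-\sum m_i$. The Gromov--Witten count of rational curves of class $\beta$ through $|\beta|-1$ points is the value at $q=1$ of a Laurent polynomial $N_\beta(q)$. This polynomial was defined tropically by Block and G\"ottsche \cite{BG} in the toric case, and by Arg\"uz and Bousseau \cite{AB} in general. Its value at $q=-1$ is Welschinger's signed count of real curves, at least for $n\le 6$ \cite{AB}. The complex counts are determined by the WDVV equations \cite{KM,GP}, and the real counts by the open WDVV equations \cite{HS,Chen}. For general $q$ there are algorithms based on tropical curves and floor diagrams \cite{BG,AB}, but we know of no differential equation for these polynomials in the literature.

We assemble all the polynomials into the series
\begin{equation}\label{eq:Phi}
\Phi:=\sum_{d\ge1}Q^d\sum_{\substack{m_1,m_2,\ldots\ge0\\ \sum m_i=3d-1}}N_{dH-\sum m_iE_i}(q)\,y_1^{m_1}y_2^{m_2}\cdots,
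\end{equation}
in which a point condition is recorded as a multiplicity $m_i=1$. The coefficient of $Q^d$ is a symmetric function of the $y_i$, and hence a polynomial in the variables
\begin{equation}\label{eq:Miwa}
T_k=\frac{(-1)^{k-1}}{k^2[k]}\,p_k,\qquad p_k:=\sum_iy_i^k,\qquad [k]:=\frac{q^{k/2}-q^{-k/2}}{q^{1/2}-q^{-1/2}}.
\end{equation}

Our main result, Theorem~\ref{thm:main}, says that $\Phi$ is a solution of the dKP hierarchy with times $T_k$, and that the hierarchy determines it. The only further input is that one line passes through two points, and that $N_\beta=0$ if $d\ge2$ and some $m_i\ge d$. For example, the first equation of the hierarchy says that, for $|\beta|\ge5$ and two additional exceptional classes $E,E'$,
\begin{align}\label{eq:recursion}
N_\beta={}&(q+5+q^{-1})N_{\beta-2E}-4(q+2+q^{-1})N_{\beta-2E-2E'}+3(q+1+q^{-1})N_{\beta-3E}\\
&+\frac12\sum_{\beta_1+\beta_2=\beta}\binom{|\beta|-4}{|\beta_1|-2}N_{\beta_1}N_{\beta_2}.\notag
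\end{align}
Unlike Kontsevich's formula, this relation does not involve the intersection number $\beta_1\cdot\beta_2$. To our knowledge the theorem is new even at $q=1$.

The proof has a geometric half and an algebraic half. We first pass to invariants relative to a smooth cubic $D$. A class in $H^1(D)$ pushes forward to zero in the surface, and we degenerate an invariant containing this zero class as an insertion. The resulting identity is the hierarchy. We then show that the hierarchy has at most one solution obeying the bound on multiplicities. This comes down to the absence of long gaps in the Taylor series of a power of the quantum dilogarithm.

The Gelfand--Dickey hierarchies appear at the roots of unity, where \eqref{eq:Miwa} has poles. Let $\cL$ be the Lax function of $\Phi$, and let $q$ be a primitive $r$-th root of unity. We prove in Theorem~\ref{thm:roots} that
\[
L=\cL^r+\sum_{k\ge1}c_k\cL^{-rk}
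\]
is a polynomial of degree $r$, where the $c_k$ are explicit generating series of the \emph{unrefined} counts, evaluated at $Q^r$ and $y_i^r$. This polynomial obeys \eqref{eq:GD} after a triangular change of times. Consequently, the refined counts satisfy WDVV equations in $r-1$ variables at every root of unity. We expect these equations to couple to the quantum cohomology of $\PP^2$, as the open WDVV equations do for $r=2$, but we do not prove this.

Several ingredients have precedents. The series $B_b$ of Section~\ref{sec:geo}, at $T=0$, are the theta functions of the pair $(X,D)$. Their multiplicative structure was studied in genus zero by Gr\"afnitz \cite{Gra} and Wang \cite{Wang}, and their refinement for del Pezzo surfaces by Gr\"afnitz, Ruddat, Zaslow and Zhou \cite{GRZ,GRZZ}. The exchange of blow-ups for tangency conditions is due to Gross--Pandharipande--Siebert \cite{GPS} and, in the refined setting, to Bousseau \cite{Bou20}. Odd classes of an elliptic curve were used to produce relations by Okounkov and Pandharipande \cite{OP}. Theorem~\ref{thm:roots} is analogous to the quantum Frobenius property of theta functions proved by Mandel \cite{Man}, although the argument is different.

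\subsection{Plan of the paper}

Section~\ref{sec:background} fixes notation and lists the results that we quote. In Section~\ref{sec:geo} we define the relative correlators, compare them with the polynomials $N_\beta$, and prove the basic relation among them. Section~\ref{sec:alg} contains the uniqueness statement, the main theorem, and the reduction at roots of unity. Section~\ref{sec:rspin} discusses the link with $r$-spin theory and the WDVV equations.

\section{Background on refined curve counting}\label{sec:background}

We work over $\CC$, and all source curves are connected. Let $u$ be a formal variable and put
\[
q=e^{iu},\qquad v=q^{1/2}=e^{iu/2},\qquad \cS:=\frac{\sin(u/2)}{u/2}.
\]
Both $\cS$ and $[k]$ are invertible in $\QQ[[u]]$. Suppose that $M_g$, $g\ge0$, are moduli spaces of absolute or relative stable maps to a surface whose discrete data differ only in the genus. Their \emph{refined class} is
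\[
[M]^{\rf}:=\sum_{g\ge0}(-1)^gu^{2g}\,\lambda_g\cap[M_g]^{\vir},
\]
where $\lambda_g$ is the top Chern class of the Hodge bundle $\mathbb{E}$. All the terms have the same dimension, namely the virtual dimension of $M_0$.

Let $X$ be a smooth projective rational surface, and let $\beta$ be a class with $|\beta|:=-K_X\cdot\beta\ge1$. If $M_g=\M_{g,|\beta|-1}(X,\beta)$, then the \emph{BPS polynomial} of \cite{AB} is
\[
N_\beta:=\cS^{2-|\beta|}\int_{[M]^{\rf}}\prod_{i=1}^{|\beta|-1}\ev_i^*\pt.
\]
It belongs to $\ZZ[q,q^{-1}]$ by the integrality and finiteness theorems of Zinger and Doan--Walpuski; see \cite[Sections~1.2 and~3]{AB}. On toric del Pezzo surfaces it equals the Block--G\"ottsche polynomial \cite[Theorem~A]{AB}, a result that builds on \cite{Bou19}.

We will need three standard facts. The first is Mumford's relation \cite{Mum}: $\lambda_g^2=0$ for $g>0$.

The second is Li's degeneration formula \cite{Li}. Let $\cX\to\Aone$ be a projective family of surfaces with smooth total space, whose only singular fiber is a transverse union of two surfaces along a smooth curve $D_0$. We allow relative conditions along a divisor $\cD\subset\cX$ that is smooth over $\Aone$. The insertions may be $\psi$-classes and classes of $\cX$ at interior markings, and classes of $\cD$ at relative markings. The formula writes an invariant of the general fiber as a sum over connected bipartite graphs. A vertex stands for a space of relative maps to one of the two surfaces, and an edge of weight $e$ for a pair of relative markings of order $e$ along $D_0$. The class $\lambda_g$ vanishes if the graph has a cycle, and is otherwise the product of the corresponding classes of the vertices \cite{Bou19}. For refined classes the sum therefore runs over \emph{trees}. A tree contributes the integral, against the product of the refined classes of its vertices, of the insertions and of $e$ times the diagonal class of $D_0$ for each edge of weight $e$, divided by the number of automorphisms of the tree.

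The third is the multiple cover formula of Bryan and Pandharipande \cite{BP}, in the form used in \cite{Bou20}. Let $C$ be a $(-1)$-curve that meets the relative divisor transversally at one point. Then the space $M$ of maps of class $eC$ with a single relative marking satisfies
\begin{equation}\label{eq:cover}
\deg\,[M]^{\rf}=\frac{(-1)^{e-1}}{e}\,\frac{u}{2\sin(eu/2)}=\frac{(-1)^{e-1}}{e\,[e]\,\cS}.
\end{equation}

\section{Refined theory: geometry}\label{sec:geo}

In this section, $X$ is a smooth projective rational surface and $D\in|-K_X|$ is a smooth connected curve, necessarily of genus one. In the main example, $X_n$ is the blow-up of $\PP^2$ at $n$ distinct points of a smooth cubic, no three of them collinear, and $D$ is the strict transform of the cubic.

\subsection{Definition of the relative correlators}

Let $b_1,\ldots,b_l$ be positive integers with sum $|\beta|$, where $l\ge1$. Let $M_g$ be the space of genus-$g$ relative stable maps to $(X,D)$ of class $\beta$ with ordered relative markings of orders $b_1,\ldots,b_l$. The class $[M]^{\rf}$ has dimension $l-1$, so its push-forward under the evaluation map is a divisor class on $D^l$. Consider the map
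\[
\sigma\colon D^l\to\Pic^{|\beta|}(D),\qquad (x_1,\ldots,x_l)\mapsto\cO_D\Big(\sum b_ix_i\Big).
\]

\begin{lemma}\label{lem:rho}
There is a unique series $\rho_\beta(b_1,\ldots,b_l)\in\QQ[[u]]$, symmetric in the $b_i$, such that $\ev_*[M]^{\rf}=\rho_\beta(b_1,\ldots,b_l)\,\sigma^*\pt$ in $H^2(D^l)[[u]]$.
\end{lemma}
\begin{proof}
As $X$ is rational, $\beta$ determines a line bundle $\cO_X(\beta)$. We claim that $\sigma\circ\ev$ is constant with value $\cO_X(\beta)|_D$. This is clear when the target is not expanded. Each additional component of an expanded target is a ruled surface over $D$. If the curve that it contains has degree $\delta$ over $D$, then this curve contributes $\delta D$ to $\beta$, and its restrictions to the outer and inner sections differ by $\cO_X(\delta D)|_D$. The claim follows.

Thus $\ev_*[M]^{\rf}$ is a linear combination of the components of one fiber of $\sigma$. These components are translates of one another, so each is homologous to a rational multiple of the whole fiber.
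\end{proof}

We define the \emph{relative correlators} and their potential by
\begin{gather*}
\langle b_1,\ldots,b_l\rangle_\beta:=\cS^{2-l}\,b_1^2\cdots b_l^2\,\rho_\beta(b_1,\ldots,b_l),\\
F:=\sum_\beta Q^\beta\sum_{l\ge1}\frac1{l!}\sum_{b_1+\cdots+b_l=|\beta|}\langle b_1,\ldots,b_l\rangle_\beta\,T_{b_1}\cdots T_{b_l}.
\end{gather*}
For $X=\PP^2$ we write $Q^d$ for $Q^{dH}$. We abbreviate $\pd_k=\pd/\pd T_k$ and $F_{ab}=\pd_a\pd_bF$, and similarly for higher derivatives.

Write $\rho=\rho_\beta(b_1,\ldots,b_l)$. If we insert $\pt$ at all the markings but the first two, we are left with the class $\rho\,[Z]$ on $D^2$, where $Z=\{b_1x_1+b_2x_2=\mathrm{const}\}$. The curve $Z$ has degree $b_1^2$ over the second factor. Moreover, $b_1\mathrm{pr}_1^*\alpha+b_2\mathrm{pr}_2^*\alpha$ vanishes on $Z$ for every $\alpha\in H^1(D)$. Hence
\begin{equation}\label{eq:push}
\mathrm{pr}_{2*}\big(\rho\,[Z]\big)=b_1^2\rho,\qquad \mathrm{pr}_{2*}\big(\rho\,[Z]\cdot\mathrm{pr}_1^*\alpha\big)=-\frac{b_2}{b_1}\cdot b_1^2\rho\,\alpha.
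\end{equation}
For any $l\ge1$, the invariant with $\pt$ at all the markings but the first equals $b_1^2\rho$.

\subsection{Properties of the relative correlators}

Let $\cX$ be the blow-up of $X\times\Aone$ along $D\times\{0\}$. Its special fiber is $X\cup P$, where $\pi\colon P\to D$ is a ruled surface glued to $X$ along a section $D_0$. The strict transform $\cD\cong D\times\Aone$ of $D\times\Aone$ meets $P$ in a section $D_\infty$ disjoint from $D_0$.

The next lemma is the reason why the hierarchy is dispersionless for every $q$. In it, $Y$ is the blow-up of $P$ at finitely many distinct points of $D_\infty$, possibly none, and $U\subset D$ is the locus over which $\pi\colon Y\to D$ is smooth.

\begin{lemma}\label{lem:ruled}
Let $M_g$ be a space of maps to $Y$ of a fixed class, relative either to $D_0$ or to $D_0$ and the strict transform of $D_\infty$.
\begin{enumerate}
\item If the class has positive degree over $D$, then $[M]^{\rf}=0$.
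\item Otherwise each map lands in one fiber of $\pi$, so the evaluation maps at the relative markings all coincide with a single map $M_g\to D$. For $g>0$, the class $\lambda_g\cap[M_g]^{\vir}$ vanishes over $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), $M_0$ is empty, and for $g>0$ a nonzero holomorphic one-form on $D$ pulls back to a nowhere vanishing section of $\mathbb{E}$. In case (b), the part of $M_g$ over $U$, if nonempty, is a bundle whose fiber is a space of relative maps to $\PP^1$. Its virtual class is the fiberwise virtual class times the Euler class of $\mathbb{E}^\vee\otimes T_D$ \cite[Section~1.2]{MP}. Since $T_D$ is trivial, this Euler class is $(-1)^g\lambda_g$, and Mumford's relation applies.
\end{proof}

We record a consequence. Consider a vertex that maps to a multiple of the fiber class, relative to both sections, with $l$ relative markings and no interior marking. Its refined class has dimension $l-1\ge1$ and is pushed forward to the curve $D$, so it contributes only if $l=2$. The vertex is then a totally ramified cover of a fiber, of some degree $e$, and its class, which can be computed over $U$, is $\frac1e[D]$. The factor $\frac1e$ cancels the weight of the adjacent edge. We call such a vertex a \emph{tube}. It just transfers a relative marking from $D_\infty$ to $D_0$.

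\begin{lemma}\label{lem:absolute}
If $|\beta|=k\ge1$, then $N_\beta=\langle1,\ldots,1\rangle_\beta$, with $k$ entries.
\end{lemma}
\begin{proof}
Apply the degeneration formula to $\cX$ without the divisor $\cD$, and let the $k-1$ points specialize to distinct fibers of $P$. By Lemma~\ref{lem:ruled}, a contributing $P$-vertex is a genus-zero cover of a fiber, so it carries at most one of the points. Suppose that it has degree $e$ and $l$ edges. If it carries no point, its class has dimension $e+l-1$ and is pushed forward to $D$. If it carries a point, the point condition leaves a class of dimension $e+l-2$ over a single point of $D$. In both cases we must have $e=l=1$, and the resulting class is $[D]$ or $\pt$, respectively.

So there is just one $X$-vertex, with $k$ edges of weight one, and $k-1$ of these carry the class $\pt$. The absolute invariant is therefore $\rho_\beta(1,\ldots,1)$, and the powers of $\cS$ in the two definitions agree.
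\end{proof}

\begin{prop}\label{prop:blowup}
Let $F$ be the potential of $\PP^2$. Under the substitution \eqref{eq:Miwa} with variables $y_1,\ldots,y_n$, for any $l\ge1$ we have
\[
\pd_{b_1}\cdots\pd_{b_l}F=\sum_\beta\langle b_1,\ldots,b_l\rangle_\beta\;Q^dy_1^{m_1}\cdots y_n^{m_n},
\]
where the sum is over the classes $\beta=dH-\sum m_iE_i$ on $X_n$ with $d\ge1$ and $|\beta|=\sum b_j$.
\end{prop}
\begin{proof}
Let $x_1,\ldots,x_n\in D$ be the centers of the blow-up. Take the family $\cX$ for $\PP^2$ and blow up the sections $\{x_i\}\times\Aone\subset\cD$. The general fiber is $X_n$ and the special fiber is $\PP^2\cup Y$. The fiber of $Y$ over $x_i$ consists of two $(-1)$-curves: $C_i$, which meets $D_0$, and $E_i$, which meets the strict transform of $D_\infty$. We apply the degeneration formula relative to the strict transform of $\cD$, with $\pt$ inserted at all the markings but one.

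By Lemma~\ref{lem:ruled}, the $Y$-vertices map to fibers. Since $d\ge1$, the tree must then have a $\PP^2$-vertex. A $Y$-vertex whose class is a multiple of the whole fiber is a tube. Any other $Y$-vertex lies over some $x_i$, so its evaluation maps are constant. The two sections form an anticanonical divisor of $Y$, so the dimension of its refined class is one less than its number of relative markings. It therefore has exactly one relative marking, and its class is $eC_i$ or $eE_i$. In the second case it has no edge, which is impossible in a connected tree.

Thus there is a single $\PP^2$-vertex, with $l$ tubes and any number of leaves of class $eC_i$ attached to it. By \eqref{eq:cover}, such a leaf, together with its edge, inserts a marking of order $e$ with the class $\pt$ and the weight $(-1)^{e-1}y_i^e/([e]\,\cS)$. In the potential $F$, a marking of order $e$ has the weight $e^2T_e/\cS$. The automorphisms of the tree supply the factorials of Taylor's formula, and so the sum over the leaves is the substitution \eqref{eq:Miwa}.
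\end{proof}

In particular, for $d\ge1$ the correlators vanish if some $m_i$ is negative, and they do not change when a point of multiplicity zero is added. By Lemma~\ref{lem:absolute}, the series \eqref{eq:Phi} is $\Phi=\pd_1F$. More generally,
\begin{equation}\label{eq:points}
\pd_1^kF=\sum_{d\ge1,\ |\beta|=k}N_\beta\,Q^dy_1^{m_1}y_2^{m_2}\cdots,\qquad k\ge1.
\end{equation}

\subsection{The residue relation}

We return to an arbitrary pair $(X,D)$. For $b\ge1$, define a Laurent series in $w^{-1}$ by
\[
B_b(w):=w^b+\sum_{e\ge1}\frac{F_{be}}{e}\,w^{-e}.
\]
We write $\res$ for the coefficient of $w^{-1}$.

\begin{prop}\label{prop:residue}
For all $a,b,c\ge1$, we have $\res\big(B_aB_b\,\pd_wB_c\big)=0$.
\end{prop}
\begin{proof}
Choose $\theta,\theta'\in H^1(D)$ with $\theta\theta'=\pt$. Let $\gamma\in H^3(\cX)$ be the push-forward of $\theta$ from $\cD\cong D\times\Aone$. Its restriction to the general fiber lies in $H^3(X)=0$. Its restriction to the component $X$ of the special fiber is zero as well, and its restriction to $P$ is $[D_\infty]\cdot\pi^*\theta$.

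Consider the refined invariant of $(X,D)$ of class $\beta$ with the following markings:
\begin{itemize}
\item one interior marking, with the insertion $\psi\cdot\ev^*\gamma$;
\item two relative markings of orders $a$ and $b$, with the insertion $1$;
\item one relative marking of order $c$, with the insertion $\theta'$;
\item relative markings of orders $k_1,\ldots,k_s$, with the insertion $\pt$.
\end{itemize}
The refined class has complex dimension $s+3$, which matches the degree of the insertions. The invariant vanishes because $\gamma$ does. Let us compute it by the degeneration formula.

By Lemma~\ref{lem:ruled}, all the $P$-vertices are genus-zero covers of fibers. One of them, say $V$, carries the interior marking, and the others are tubes. If $V$ has $l$ relative markings in total, its moduli space has dimension $l$. Multiplying by $\psi\cdot\ev^*[D_\infty]$ and pushing forward to $D$ gives a class of dimension $l-2$, which is then multiplied by $\theta$. Hence $l=3$. The class is then $[D]$ times the integral of $\psi\cdot\ev^*\pt$ over the space of genus-zero maps to $(\PP^1,\{0,\infty\})$ with three relative markings and one interior marking. A rational function with a prescribed divisor is determined by its value at one other point, and the component carrying the interior marking is never contracted by the stabilization of the source. So this integral equals $\int_{\M_{0,4}}\psi=1$.

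Each of the three relative markings of $V$ is the root of a \emph{branch} of the tree. A branch rooted on $D_\infty$ is just one of the given relative markings. A branch rooted on $D_0$ consists of an edge, an $X$-vertex, and tubes leading to some of the given relative markings. There are no other vertices, since a tube has only one edge. Each branch defines a class in $H^*(D)$, and the tree contributes the integral over $D$ of $\theta$ times the product of the three classes.

Suppose that a branch contains $i$ of the two markings with the insertion $1$, and $j\in\{0,1\}$ markings with the insertion $\theta'$. Since an $X$-vertex gives a divisor class, the class of the branch lies in $H^{2-2i-j}(D)$; this also holds for a branch rooted on $D_\infty$. So no branch of a contributing tree contains two of the markings of orders $a,b,c$. It follows that each of the three branches contains exactly one of them. In particular, the tree has no automorphisms.

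Now multiply by $Q^\beta\frac1{s!}\prod_i(k_i^2T_{k_i}/\cS)$, and sum over $\beta$, $s$ and the $k_i$. Record a branch whose root has order $e$ by $w^e$ if the root lies on $D_\infty$, and by $w^{-e}$ if it lies on $D_0$. By the first formula in \eqref{eq:push}, the branches that contain the marking of order $a$ and have an edge of weight $e$ add up to $e\cdot F_{ae}/e^2$. So all the branches containing this marking add up to $B_a$, and in the same way we get $B_b$. By the second formula in \eqref{eq:push}, the branches containing the marking of order $c$ add up to
\[
\Big(w^c-\sum_{e\ge1}\frac ec\cdot\frac{F_{ce}}e\,w^{-e}\Big)\theta'=\frac1c\,w\,\pd_wB_c\cdot\theta'.
\]
Finally, the orders of $V$ along $D_0$ and along $D_\infty$ have the same sum, which means that we must take the coefficient of $w^0$ in the product. The total is $\frac1c\res(B_aB_b\,\pd_wB_c)$, and it is zero.
\end{proof}

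\subsection{Base cases}

The remaining geometric input is elementary.

\begin{lemma}\label{lem:base}
Let $\beta=dH-\sum_{i=1}^nm_iE_i$ be a class on $X_n$ with $d\ge1$.
\begin{enumerate}
\item If $m_1\ge d$ and some correlator of class $\beta$ is nonzero, then $m_1=d$ and $|\beta|\ge d$.
\item If $\beta=e(H-E_1-E_2)$, then $\langle e\rangle_\beta=(-1)^{e-1}/(e\,[e])$.
\item The correlators of $\beta$ equal those of the class $2dH-\sum_{i=1}^nm_iE_i-d(E_{n+1}+E_{n+2}+E_{n+3})$ on $X_{n+3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The class $\beta$ is represented by a connected effective curve. Since $H-E_1$ is the fiber class of a morphism $X_n\to\PP^1$, we get $m_1=d$, and the curve lies in one fiber. A reducible fiber has two components, of classes $H-E_1-E_j$ and $E_j$. Thus $\beta$ is $d(H-E_1)$ or $d(H-E_1-E_j)+kE_j$ with $k\ge0$, and $|\beta|\ge d$ in either case.

(b) This is \eqref{eq:cover}, since $\langle e\rangle_\beta=\cS\deg\,[M]^{\rf}$.

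(c) Regard $\beta$ as a class on $X_{n+3}$. Contract $E_1,\ldots,E_n$ and the three lines through pairs of the last three points. This presents $(X_{n+3},D)$ in a second way as a blow-up of the plane at distinct points of a smooth cubic, and in the new basis $\beta$ has the stated form. The proof of Proposition~\ref{prop:blowup} applies to any distinct points of any smooth cubic, and $F$ does not depend on the cubic by deformation invariance.
\end{proof}

\section{Refined theory: algebra}\label{sec:alg}

After recalling the dKP hierarchy in Section~\ref{subsec:dKP}, we single out a special solution in Section~\ref{subsec:special}. Section~\ref{subsec:main} identifies it with $\Phi$, and Section~\ref{subsec:roots} treats the roots of unity.

\subsection{Review of the dispersionless KP hierarchy}\label{subsec:dKP}

The facts in this subsection are standard; see \cite{TT,Teo}. Let $\Phi$ be an element of a commutative $\QQ$-algebra with commuting derivations $\pd_1,\pd_2,\ldots$. Put
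\[
z(w):=w+\sum_{k\ge1}\frac{\pd_k\Phi}{k}\,w^{-k}.
\]
The inverse series $\cL(z)=z+O(z^{-1})$ is the \emph{Lax function} of $\Phi$. We say that $\Phi$ \emph{solves the dKP hierarchy} if
\begin{equation}\label{eq:Lax}
\pd_b\cL=\{(\cL^b)_+,\cL\},\quad b\ge1,\qquad\text{where}\quad\{f,g\}:=\pd_zf\,\pd_1g-\pd_1f\,\pd_zg,
\end{equation}
and the subscript $+$ denotes the polynomial part in $z$.

Let $G_b(w)$ be the result of substituting $z(w)$ into $(\cL^b)_+$. It is the unique polynomial in $z(w)$ of the form $w^b+O(w^{-1})$. By the chain rule, the difference of the two sides of \eqref{eq:Lax} is $-\pd_z\cL\cdot(\pd_bz-\pd_1G_b)|_{w=\cL}$. So \eqref{eq:Lax} is equivalent to
\begin{equation}\label{eq:flows}
\pd_bz(w)=\pd_1G_b(w),\quad b\ge1.
\end{equation}
Up to terms at least quadratic in the $\pd_k\Phi$, the series $G_b$ and $z(w)^b$ have the same coefficients at negative powers of $w$. Thus the coefficient of $w^{-a}$ in \eqref{eq:flows} reads
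\begin{equation}\label{eq:linear}
\frac{\pd_a\pd_b\Phi}{ab}=\frac{\pd_1\pd_{a+b-1}\Phi}{a+b-1}+\pd_1U_{ab}(\pd_1\Phi,\pd_2\Phi,\ldots),
\end{equation}
where $U_{ab}$ is a universal polynomial with no constant or linear terms.

\subsection{The special solution}\label{subsec:special}

In this subsection, $K$ is any field of characteristic zero, and $v\in K^*$ is either equal to $1$ or not a root of unity. Then $[k]=v^{k-1}+v^{k-3}+\cdots+v^{1-k}$ is nonzero, and \eqref{eq:Miwa} identifies $K[T_1,T_2,\ldots]$ with the ring of symmetric functions in $y_1,y_2,\ldots$. A series $\sum_{d\ge1}Q^d\Phi_d$ over this ring is a \emph{special solution} if it solves the dKP hierarchy and
\begin{enumerate}
\item $\Phi_d$ is homogeneous of degree $3d-1$ in the $y_i$;
\item $\Phi_1=\sum_{i<j}y_iy_j$;
\item for $d\ge2$, no monomial of $\Phi_d$ is divisible by $y_1^d$.
\end{enumerate}

\begin{prop}\label{prop:unique}
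There is at most one special solution.
\end{prop}

For the proof, define polynomials $h_m(s)$ by
\[
e^{s\,\ell(y)}=\sum_{m\ge0}h_m(s)\,y^m,\qquad \ell(y):=\sum_{k\ge1}\frac{(-1)^{k-1}}{k\,[k]}\,y^k.
\]
Then $h_0=1$, $h_1=s$ and $\deg h_m=m$. For $m\ge1$ we have $h_m=s\,\widetilde h_m$ with $\widetilde h_m(0)\ne0$.

\begin{lemma}\label{lem:gap}
For $d\ge1$, the polynomials $\widetilde h_d,\ldots,\widetilde h_{2d-1}$ have no common root in the algebraic closure of $K$.
\end{lemma}
\begin{proof}
Let $s_0$ be a common root. Then $s_0\ne0$, and $e^{s_0\ell(y)}=A(y)+O(y^{2d})$ for a polynomial $A$ of degree at most $d-1$ with $A(0)=1$. Hence $s_0\ell-\log A=O(y^{2d})$. Apply the linear operator $y^k\mapsto k[k]y^{k-1}$. It sends $\ell$ to $1/(1+y)$, and it sends $\log A$ to
\[
R:=\frac{d}{dy}\,\frac{yA'(y)}{A(y)}\quad\text{if $v=1$},\qquad R:=\frac1{v-v^{-1}}\,\frac{d}{dy}\log\frac{A(vy)}{A(y/v)}\quad\text{if $v\ne1$}.
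\]
In both cases $A(vy)A(y/v)R$ is a polynomial, and $R=O(y^{-2})$ at infinity. Therefore
\[
(1+y)\,A(vy)A(y/v)\Big(\frac{s_0}{1+y}-R\Big)
\]
is a polynomial of degree at most $2d-2$. It vanishes to order at least $2d-1$ at $y=0$, so it is zero. But then $s_0/(1+y)=O(y^{-2})$ at infinity, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Suppose that two special solutions agree modulo $Q^d$, where $d\ge2$. Let $\varphi$ be the difference of their coefficients of $Q^d$, and put $\nu=3d-1$. We must show that $\varphi=0$.

Set $\tau_k=kT_k$. The nonlinear term of \eqref{eq:linear} involves only lower powers of $Q$, so $\pd^2\varphi/\pd\tau_a\pd\tau_b$ depends only on $a+b$. Consequently, for $a_1+\cdots+a_l=\nu$, the constant $\pd^l\varphi/\pd\tau_{a_1}\cdots\pd\tau_{a_l}$ depends only on $l$. Call it $\chi(s^l)$, and extend $\chi$ linearly to the span of $s,\ldots,s^\nu$. By Taylor's formula, $\varphi$ is obtained by applying $\chi$ to the part of degree $\nu$ in the $y_i$ of
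\[
\exp\Big(s\sum_k\tau_k\Big)=\prod_ie^{s\,\ell(y_i)}.
\]
So the coefficient of $\prod y_i^{m_i}$ in $\varphi$ is $\chi\big(\prod h_{m_i}\big)$, and by (c) it vanishes whenever $m_1\ge d$.

Fix $m$ with $d\le m\le\nu-1$. The polynomials $h_kh_1^{\nu-m-k}$, $1\le k\le\nu-m$, have degree $\nu-m$, and their orders of vanishing at $s=0$ are $\nu-m,\ldots,1$. Hence they have the same span as $s,\ldots,s^{\nu-m}$. It follows that
\begin{equation}\label{eq:kills}
\chi\big(s^2\,\widetilde h_m\,g\big)=0\qquad\text{if $d\le m\le\nu-1$ and $\deg g\le\nu-m-1$}.
\end{equation}

By Lemma~\ref{lem:gap}, some linear combination $\widetilde h$ of $\widetilde h_d,\ldots,\widetilde h_{2d-1}$ is coprime to $\widetilde h_d$. Any polynomial $f$ of degree at most $\nu-2=3d-3$ can then be written as
\[
f=g_1\widetilde h_d+g_2\widetilde h,\qquad\deg g_2\le d-2.
\]
Since $\deg(g_2\widetilde h)\le3d-4$, we have $\deg g_1\le2d-2=\nu-d-1$. Also, $d-2\le\nu-m-1$ for all $m\le2d-1$. So \eqref{eq:kills} gives $\chi(s^2f)=0$, that is, $\chi(s^l)=0$ for $2\le l\le\nu$. Finally, the coefficient of $y_1^\nu$ gives $0=\chi(h_\nu)=\widetilde h_\nu(0)\,\chi(s)$. Thus $\chi=0$ and $\varphi=0$.
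\end{proof}

\subsection{The refined potential and the special solution}\label{subsec:main}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $X$ be a smooth projective rational surface with a smooth connected anticanonical curve, and let $F$ be its potential. Then $\pd_1F$ solves the dKP hierarchy, and $G_b=B_b$ for all $b\ge1$.
\item The generating series \eqref{eq:Phi} of the BPS polynomials of all the blow-ups of $\PP^2$ is the unique special solution over $\QQ(v)$. The same holds over $\CC$ after specializing $v$ to $1$, or to any nonzero number that is not a root of unity.
\end{enumerate}
\end{thm}

In the terminology of \cite{TT}, part (a) says that $-F$ is the logarithm of a dispersionless tau-function.

\begin{proof}
(a) The series $z(w)$ attached to $\pd_1F$ is $B_1$. For all $m,c\ge1$ we have
\[
\res(\pd_wB_c)=0,\qquad\res(B_m\,\pd_wB_c)=F_{mc}-F_{cm}=0.
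\]
Write $B_1B_b=B_{b+1}+\sum_{m=1}^b\kappa_mB_m+\kappa_0+J$, where the $\kappa_m$ do not depend on $w$ and $J=\sum_{c\ge1}J_cw^{-c}$. By Proposition~\ref{prop:residue},
\[
c\,J_c=\res(J\,\pd_wB_c)=0
\]
for every $c$, so $J=0$. By induction, each $B_b$ is a polynomial in $B_1$. Since $B_b=w^b+O(w^{-1})$, we get $B_b=G_b$. Equation \eqref{eq:flows} now reads $\pd_bB_1=\pd_1B_b$, and this is the symmetry of the third derivatives of $F$.

(b) We have $\Phi=\pd_1F$ for $X=\PP^2$, so $\Phi$ solves the hierarchy. It is homogeneous by definition. The other two conditions follow from Lemma~\ref{lem:base}(a) with $|\beta|=1$ and Lemma~\ref{lem:base}(b) with $e=1$. The coefficients of $\Phi$ are Laurent polynomials in $v$, so all these properties survive specialization. Uniqueness is Proposition~\ref{prop:unique}.
\end{proof}

From now on, $F$ is the potential of $\PP^2$.

\begin{cor}
Relation \eqref{eq:recursion} holds for every class $\beta$ on $X_n$ with $d\ge1$ and $|\beta|\ge5$. The sum in it runs over the ordered pairs of classes of positive degree with $|\beta_1|,|\beta_2|\ge2$.
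\end{cor}
\begin{proof}
We have $B_2=B_1^2-2F_{11}$, and the coefficient of $w^{-2}$ gives
\begin{equation}\label{eq:first}
\tfrac14F_{22}-\tfrac13F_{13}=\tfrac12F_{11}^2.
\end{equation}
Let $\mu_m$ be the operator that adjoins a new variable $y$ and takes the coefficient of $y^m$. By \eqref{eq:Miwa},
\[
\pd_2=2[2](\pd_1^2-2\mu_2),\qquad\pd_3=3[3](\pd_1^3-3\pd_1\mu_2+3\mu_3).
\]
Since $[2]^2=q+2+q^{-1}$ and $[3]=q+1+q^{-1}$, we obtain
\[
\tfrac14\pd_2^2-\tfrac13\pd_1\pd_3=\pd_1^4-(q+5+q^{-1})\,\pd_1^2\mu_2+4[2]^2\mu_2^2-3[3]\,\pd_1\mu_3.
\]
Now apply $\pd_1^{|\beta|-4}$ to \eqref{eq:first} and use \eqref{eq:points}.
\end{proof}

\begin{rmk}
As a check, relation \eqref{eq:recursion}, together with the values $1$ and $0$ for the classes of zero and negative arithmetic genus that occur in it, gives
\begin{align*}
N_{3H}=N_{4H-2E_1-2E_2}&=q+10+q^{-1},\\
N_{4H-2E_1}&=q^2+12q+70+12q^{-1}+q^{-2},\\
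N_{4H}&=q^3+13q^2+94q+404+94q^{-1}+13q^{-2}+q^{-3}.
\end{align*}
These are the known Block--G\"ottsche polynomials. At $T=0$ one finds
\[
B_1=w+[2]\,Qw^{-2}+[5]\,Q^2w^{-5}+[2]^2[8]\,Q^3w^{-8}+\cdots,
\]
in agreement with the quantum mirror map of local $\PP^2$ computed in \cite{GRZZ}.
\end{rmk}

\begin{cor}
The special solution determines all the relative correlators of $\PP^2$, with arbitrary tangency conditions along the cubic.
\end{cor}
\begin{proof}
Since $B_b=G_b$, each $F_{ab}$ is a polynomial in the $\pd_k\Phi$. This determines the correlators with at least two entries. By Lemma~\ref{lem:base}(c) and Proposition~\ref{prop:blowup}, $\langle3d\rangle_{dH}$ is the coefficient of $Q^{2d}(y_1y_2y_3)^d$ in $\pd_{3d}F$, and this coefficient involves only correlators with at least two entries.
\end{proof}

By a theorem of Bousseau \cite{Bou23}, the series $\langle3d\rangle_{dH}$ encode the intersection Betti numbers of the moduli spaces of one-dimensional semistable sheaves on $\PP^2$. So these numbers, too, are determined by the hierarchy.

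\subsection{Gelfand--Dickey reduction at roots of unity}\label{subsec:roots}

At a root of unity we must use the variables $p_k$. Let $\cR:=\QQ[v^{\pm1}][p_1,p_2,\ldots][[Q]]$. This ring contains $\Phi$ and is preserved by the derivations
\[
\pd_k=(-1)^{k-1}k^2[k]\,\frac{\pd}{\pd p_k}.
\]
Hence it contains all the $F_{ab}$ and all the coefficients of $\cL$.

Fix $r\ge2$ and a primitive $r$-th root of unity. It has a square root $v_0$ with $v_0^r=(-1)^{r-1}$. We denote the specialization $v=v_0$ by a bar. The number $[k]$ vanishes at $v_0$ if and only if $r\mid k$. Let $\Fr$ be the substitution $Q\mapsto Q^r$, $y_i\mapsto y_i^r$, which sends $p_k$ to $p_{rk}$.

\begin{thm}\label{thm:roots}
The polynomial $L:=\big(\overline{\cL}{}^{\,r}\big)_+$ satisfies
\[
L=\overline{\cL}{}^{\,r}+\sum_{k\ge1}c_k\,\overline{\cL}{}^{\,-rk},\qquad\text{where}\quad c_k:=\frac1k\Fr\big((\pd_k\Phi)|_{v=1}\big).
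\]
\end{thm}
\begin{proof}
By Theorem~\ref{thm:main}(a), we must show that $\overline B_r=w^r+\sum c_kw^{-rk}$.

We begin with an observation. Let $f$ be a scalar multiple of a derivative of $F$ of positive order. Suppose that its coefficients are rational functions of $v$ regular at $v_0$, and that $\overline f$ involves only $Q$ and the $p_{rk}$. If the monomial $Q^d\prod y_i^{m_i}$ occurs in $\overline f$, then $r$ divides every $m_i$. By Proposition~\ref{prop:blowup} and Lemma~\ref{lem:base}(c), a monomial in which some $y_j$ has exponent $d$ occurs with the same coefficient. So $r$ divides $d$ as well, and \emph{only classes divisible by $r$ occur in $\overline f$}.

The identity $\pd_kF_{re}=\pd_rF_{ke}$ shows that $\overline F_{re}$ does not depend on $p_k$ for $r\nmid k$. The classes that occur in $F_{re}$ have $|\beta|=r+e$. By the observation,
\begin{equation}\label{eq:decouple}
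\overline F_{re}=0\qquad\text{if $r\nmid e$}.
\end{equation}

Next, consider $\Psi:=(-1)^{r-1}r[r]\,\pd_rF$. We have
\[
\frac{\pd\Psi}{\pd p_k}=(-1)^{r+k}\,\frac{r[r]}{k^2[k]}\,F_{rk}.
\]
The quotient $[r]/[k]$ is regular at $v_0$, and it vanishes there if $r\nmid k$. Hence the coefficient in $\Psi$ of any monomial involving the $y_i$ is a rational function regular at $v_0$. By Lemma~\ref{lem:base}(c), the remaining coefficients are among these. So $\overline\Psi$ is defined, and it involves only $Q$ and the $p_{rk}$. By the observation, $\overline\Psi=\Fr(\widetilde\Phi)$ for a unique series $\widetilde\Phi=\sum_{d\ge1}Q^d\widetilde\Phi_d$. We claim that $\widetilde\Phi$ is a special solution for $v=1$.

The derivations $\delta_k:=(-1)^{r-1}\pd_{rk}/(r^2[r])$ preserve $\cR$. The value of $[rk]/[r]$ at $v_0$ is $(-1)^{(r-1)(k-1)}k$, so
\[
\overline\delta_k=(-1)^{k-1}k^3\frac{\pd}{\pd p_{rk}},\qquad\text{and thus}\qquad\overline\delta_k\circ\Fr=\Fr\circ\,(\pd_k|_{v=1}).
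\]
Since $\delta_k\Psi=F_{r,rk}/r$, equation \eqref{eq:decouple} gives
\begin{equation}\label{eq:Br}
\overline B_r=w^r+\sum_{k\ge1}\frac{\overline\delta_k\overline\Psi}{k}\,w^{-rk}.
\end{equation}
Let $\widetilde z$ and $\widetilde G_b$ be the series attached to $\widetilde\Phi$ in Section~\ref{subsec:dKP}. Then \eqref{eq:Br} says that $\overline B_r=(\Fr\widetilde z)(w^r)$. So $(\Fr\widetilde G_b)(w^r)$ is a polynomial in $\overline B_r$, and hence in $\overline B_1$, of the form $w^{rb}+O(w^{-1})$. It must therefore equal $\overline B_{rb}$. The identity $\pd_{rb}B_r=\pd_rB_{rb}$ can be written as $\delta_bB_r=\delta_1B_{rb}$. Specializing it at $v_0$, we get equation \eqref{eq:flows} for $\widetilde\Phi$.

The coefficient in $\widetilde\Phi$ of a class $\beta=dH-\sum m_iE_i$ is the value at $v_0$ of $(-1)^{r-1}r[r]\langle r\rangle_{r\beta}$. Here $|r\beta|=r$, so $\widetilde\Phi_d$ is homogeneous of degree $3d-1$. If the coefficient is nonzero and $m_1\ge d$, then Lemma~\ref{lem:base}(a), applied to $r\beta$, gives $m_1=d=1$. For $\beta=H-E_1-E_2$ the coefficient is $1$, by Lemma~\ref{lem:base}(b). This proves the claim.

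By Theorem~\ref{thm:main}(b), $\widetilde\Phi=\Phi|_{v=1}$, and \eqref{eq:Br} is the required formula.
\end{proof}

\begin{cor}\label{cor:GD}
For $r\nmid k$, write $L^{k/r}=\sum_{j\ge0}C_{k,j}\,\overline{\cL}{}^{\,k-rj}$ and put $\nabla_k:=\sum_{rj<k}C_{k,j}\,\overline\pd_{k-rj}$. Then the derivations $\nabla_k$ commute, $\nabla_k=\overline\pd_k$ for $k<2r$, and $L$ solves the dispersionless $r$-th Gelfand--Dickey hierarchy
\[
\nabla_kL=\{(L^{k/r})_+,L\}.
\]
\end{cor}
\begin{proof}
The $C_{k,j}$ are polynomials in the $c_i$, with $C_{k,0}=1$ and $C_{k,1}=0$. The $c_i$ involve only $Q$ and $p_r,p_{2r},\ldots$, so every $\overline\pd_k$ annihilates them. Hence the $\nabla_k$ commute, and \eqref{eq:Lax} gives $\overline\pd_kL=\{(\overline{\cL}{}^{\,k})_+,L\}$. The corollary follows by taking linear combinations.
\end{proof}

\section{Connection to $r$-spin theory}\label{sec:rspin}

In this section $v=v_0$, and we omit the bars.

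\subsection{WDVV equations at roots of unity}

The equations of Corollary~\ref{cor:GD} are those satisfied by the genus-zero Lax symbol of $r$-spin theory \cite[Section~4.2]{BCT}. For $1\le a\le r-1$, the coefficient of $z^{-1}$ in $L^{a/r}$ is $-\pd_a\Phi$, and these coefficients determine $L$. By \cite[Section~4.5]{BCT}, the universal polynomial expressing $L$ through them is, up to rescaling the variables, the derivative of the primary closed extended $r$-spin potential in the Ramond direction. Theorem~\ref{thm:roots} therefore expresses every $\pd_k\Phi$ through $\pd_1\Phi,\ldots,\pd_{r-1}\Phi$, the unrefined counts, and the closed extended $r$-spin correlators. The refined counts also inherit the associativity equations of the $r$-spin theory.

\begin{prop}\label{prop:WDVV}
The series
\[
\Gamma_{ab}^c:=-\frac{r}{c(r-c)}\,F_{a,b,r-c},\qquad1\le a,b,c\le r-1,
\]
are the structure constants of a commutative associative algebra.
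\end{prop}
\begin{proof}
Put $L'=\pd_zL$ and $g_a=\pd_z(\cL^a)_+$. The polynomials $g_1,\ldots,g_{r-1}$ form a basis modulo $L'$, and Corollary~\ref{cor:GD} gives $\pd_aL\equiv g_a\,\pd_1L\pmod{L'}$. The derivation $\pd_a$ annihilates $B_r(w)=L(z(w))$, so $\pd_az=-\pd_aL/L'$. Therefore
\[
L'\,\pd_aB_b=L'\,\pd_a(\cL^b)_+-g_b\,\pd_aL
\]
is a polynomial in $z$, congruent to $-g_ag_b\,\pd_1L$ modulo $L'$. On the other hand,
\[
\pd_aB_b=\sum_{e\ge1}\frac{F_{abe}}e\,w^{-e},\qquad\frac{g_c}{L'}=\frac{\pd_wB_c}{\pd_wB_r}=\frac cr\,w^{c-r}+O(w^{-r-1}).
\]
So the polynomial $L'\,\pd_aB_b+\sum_c\Gamma_{ab}^cg_c$ is $O(z^{-1})$, and hence zero. We conclude that the $\Gamma_{ab}^c$ are the structure constants of the product $(f,g)\mapsto fg\,\pd_1L$ on polynomials modulo $L'$, which is commutative and associative.
\end{proof}

\subsection{A conjectural open--closed system}

The closed extended potential of \cite{BCT} enlarges the closed $r$-spin theory by one variable. We expect the refined counts at an $r$-th root of unity to enlarge the quantum cohomology of the plane by $r-1$ variables in a similar way. Let
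\[
\mathcal{F}:=\frac{t_0^2t_2+t_0t_1^2}{2}+\sum_{d\ge1}N_{dH}(1)\,e^{dt_1}\frac{t_2^{3d-1}}{(3d-1)!}
\]
be the Gromov--Witten potential of $\PP^2$. The argument that gave \eqref{eq:decouple} shows that $F_{a,rk}$ vanishes at $v_0$ for $1\le a\le r-1$. Together with Lemma~\ref{lem:base}(c), this implies that $\pd_aF$ is regular at $v_0$. In these series, set $Q=e^{t_1/r}$, $p_r=t_2$, and $p_k=0$ for $k>r$.

\begin{conj}\label{conj}
Attach to the coordinates $t_i$, $0\le i\le2$, and $T_c$, $1\le c\le r-1$, the functions
\[
\frac{\pd\mathcal{F}}{\pd t_{2-i}}\qquad\text{and}\qquad t_0T_c-\frac{r}{c(r-c)}\,\pd_{r-c}F,
\]
respectively. Then the second derivatives of these $r+2$ functions are the structure constants of an associative algebra.
\end{conj}

For $r=2$, these associativity equations are the open WDVV equations, which are known to govern the Welschinger invariants of the plane \cite{HS,Chen}. Proposition~\ref{prop:WDVV} proves associativity on the ideal spanned by the directions $T_c$. The equations that mix the two sets of variables remain unproved; for each of $r=2,3,4$ we have only checked one of them, at order $Q^2$.

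\end{document}
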